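\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\Sc}{{\mathcal S}}
\newcommand{\Ln}{{\mathcal L}}
\newcommand{\Pm}{{\mathcal P}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\proofbox}{\hfill{$\Box$}\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Stationary optical tomography]{Broken geodesics without travel times
and stationary optical tomography}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.} Consider the stationary radiative transfer equation on a
simple Riemannian manifold of dimension $n\geq 2$, with the metric, the
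attenuation and the scattering kernel all unknown. We prove that the albedo
operator determines all three, up to an isometry fixing the boundary. For
$n=2$ this removes the smallness assumption on the kernel made in earlier
work. For $n\geq 3$ we assume that the kernel is positive in the forward
direction, and we find the metric by detecting which geodesics intersect. The
lengths of the broken geodesics are not needed. As an application we treat
diffuse measurements, made in an arbitrarily thin shell around the body with
neither time nor angular resolution. In a Euclidean medium of any dimension
they determine both the attenuation and the scattering coefficient. In the
plane, measurements of the fluence and the current determine the metric, the
attenuation and the whole scattering kernel.
\smallskip

\noindent{\bf AMS classification:} 35R30, 53C65, 35Q49.
\smallskip

\noindent{\bf Keywords:} Broken geodesics, radiative transfer, optical
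tomography, angularly averaged measurements.

\section{Introduction.}

\subsection{Main result}
Let $(M,g)$ be a simple Riemannian manifold of dimension $n\geq2$. This means
that $M$ is compact, $\p M$ is strictly convex, and the exponential map at
each point is a diffeomorphism from its domain onto $M$. Michel \cite{Mi}
conjectured that the distances between boundary points determine such a
manifold. This is known for $n=2$ \cite{PU}, and for $n\geq3$ when there is a
strictly convex foliation \cite{SUV}. Such a foliation need not exist
\cite{La}.

A medium which scatters gives more information. Kurylev, Lassas and Uhlmann
\cite{KLU} proved that the end points, end directions and lengths of the once
broken geodesics determine any compact manifold with boundary of dimension
$n\geq 3$; see \cite{ILS} for simple manifolds of dimension $n\geq2$. For a
simple medium with a positive scattering kernel, they read these data off
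from the time-dependent radiative transfer equation. Their measurements
resolve both time and direction. Much of optical tomography, however, uses
steady sources, and its detectors often do not resolve directions. In this
paper we remove first the time resolution and then the angular resolution.

Let $X$ be the geodesic vector field on the unit sphere bundle $SM$, and let
$\Omega_+$ and $\Omega_-$ be the sets of strictly incoming and strictly
outgoing unit vectors at $\p M$. The stationary radiative transfer equation is
\begin{equation}\label{rte}
Xu+\sigma u=Ku,\qquad Ku(x,v)=\int_{S_xM}k(x,v,v')u(x,v')\,dv'.
\end{equation}
We call $(g,\sigma,k)$ a {\it medium} if $g$ is simple,
$\sigma\in C^\infty(M)$, the kernel $k\geq0$ is continuous, and no particles
are created, in the sense that
\begin{equation}\label{sub}
\int_{S_xM}k(x,v,v')\,dv'\leq\sigma(x),\qquad
\int_{S_xM}k(x,v,v')\,dv\leq\sigma(x).
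\end{equation}
Then (\ref{rte}) has a unique bounded solution with given bounded values $F$
on $\Omega_+$. The {\it albedo operator} is $\A F=u|_{\Omega_-}$.

\begin{theorem}\label{main}
Let $(g_j,\sigma_j,k_j)$, $j=1,2$, be media on $M$ with $g_1=g_2$ at the
points of $\p M$ and $\A_1=\A_2$. If $n\geq3$, assume also that
$k_1(x,v,v)>0$ for all $(x,v)\in SM^{\rm int}$. Then there is a
diffeomorphism $\psi$ of $M$, fixing $\p M$ pointwise, such that
\[
g_1=\psi^*g_2,\qquad \sigma_1=\sigma_2\circ\psi,\qquad
k_1(x,v,v')=k_2(\psi(x),d\psi\,v,d\psi\,v').
\]
\end{theorem}

For $n\geq3$ and a known metric, the coefficients were recovered by Choulli
and Stefanov \cite{CS} and by McDowall \cite{Mc1}. What is new in this case is
the recovery of the metric. For $n=2$ the methods of these papers do not give
$k$, because single scattering is not singular enough to be separated from
multiple scattering. Uniqueness was proved for small kernels by Stefanov and
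Uhlmann \cite{SU}, and on surfaces by McDowall \cite{Mc2}; see also \cite{T}
and the survey \cite{B}. To our knowledge the problem for large kernels has
remained open, even in a Euclidean disc. Theorem \ref{main} settles it.

We do not prove Michel's conjecture. For $n\geq3$ it is the case
$\sigma_j=0$, $k_j=0$ of Theorem \ref{main}, which our positivity assumption
excludes.

\subsection{Application: Diffuse measurements}
Let $B\subset\R^n$ be the open unit ball. Consider a medium on $M=\overline B$
whose metric extends smoothly by the Euclidean one, and put $\sigma=0$, $k=0$
outside $M$. As in \cite{KLU}, the measurements are made outside the body. We
use only a shell
\[
U=\{x\in\R^n:\ R_1<|x|<R_2\},\qquad 1<R_1<R_2,
\]
which may be arbitrarily thin. For a source $h(x,v)$ supported over $U$, let
$u^h$ be the solution of $Xu+\sigma u-Ku=h$ with no radiation coming from
infinity.

Let $\Pm_0$ be the space of isotropic sources $h=h_0(x)$, and let $\Pm_1$ be
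the space of sources $h=h_0(x)+\sum_{i=1}^nh_i(x)v_i$, where all
$h_i\in C^\infty_0(U)$. The {\it diffuse measurements of order} $m=0,1$ are
\[
\Lambda^{m}(h,h')=\int_{U\times S^{n-1}}u^h\,h'\,dx\,dv,\qquad h,h'\in\Pm_m .
\]
Thus $\Lambda^0$ records the fluence $\int u^h\,dv$ in $U$ for isotropic
sources. The measurements $\Lambda^1$ include dipole sources and the current
$\int v\,u^h\,dv$ as well.

\begin{theorem}\label{diffuse}
Let $(g_j,\sigma_j,k_j)$, $j=1,2$, be two media as above.

{\rm (i)} Let $n\geq2$ and let both metrics be Euclidean. If
$\Lambda^0_1=\Lambda^0_2$, then $\sigma_1=\sigma_2$. If in addition
$k_j=\kappa_j(x)p(x,v,v')$ with a common continuous phase function $p>0$,
then $\kappa_1=\kappa_2$.

{\rm (ii)} Let $n=2$. If $\Lambda^1_1=\Lambda^1_2$, then the conclusion of
Theorem \ref{main} holds.
\end{theorem}

In the diffusion approximation, steady measurements cannot separate
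absorption from scattering \cite{AL}. By part (i), the transport equation has
no such ambiguity for measurements in a shell. The closest earlier result is
that of Bal, Langmore and Monard \cite{BLM}, who consider isotropic sources
and averaged measurements on the boundary, with known attenuation and small
scattering. Other results use directional sources \cite{L} or time resolution
\cite{BJ}.

Our proof uses analytic continuation in the radius. For this reason it does
not cover measurements on a single sphere, and it gives no useful stability
estimate.

Theorem \ref{main} is proved in Section 2 and Theorem \ref{diffuse} in
Section 3.

\section{Proof of Theorem \ref{main}}

\subsection{Auxiliary lemmata}
We use the following known results.
\begin{itemize}
\item A simple manifold is diffeomorphic to a ball, and it lies in the
interior of a larger simple manifold $\tilde M$ \cite{PSU}.
\item Let $If$ denote the integrals of $f\in C^\infty(M)$ over the maximal
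geodesics. On a simple manifold, $If=0$ implies $f=0$ (Mukhometov; see
\cite{Sh}).
\item Two simple metrics on a surface with the same boundary distances are
related by a diffeomorphism fixing the boundary pointwise \cite{PU}.
\end{itemize}

On $\Omega_\pm$ we use the measure $d\mu=|(v,\nu)_g|\,dv\,dS$, where $\nu$ is
the unit normal. The scattering relation $\Sc:\Omega_+\to\Omega_-$ takes the
entry vector of a geodesic to its exit vector. Functions on $\Omega_\pm$ are
extended to $SM$ as constants along geodesics. Let $\sigma_-(x,v)$ and
$\sigma_+(x,v)$ be the integrals of $\sigma$ over the parts of the geodesic
through $(x,v)$ which lie before and after $x$.

Let $Qf$ be the solution of $(X+\sigma)u=f$ which vanishes on $\Omega_+$.
Since $Q\sigma=1-e^{-\sigma_-}$, condition (\ref{sub}) shows that the norm of
$QK$ on $L^\infty(SM)$ is less than one. Applying this to the adjoint
equation, we see that the same is true of $KQ$ on $L^1(SM)$. Hence
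\[
R=\sum_{j\geq0}(QK)^jQ=\sum_{j\geq0}Q(KQ)^j
\]
is bounded on $L^\infty$ and $L^1$, and so on $L^2$. The unique bounded
solution of (\ref{rte}) with incoming values $F$ is
\begin{equation}\label{sol}
u=w+QKu=w+RKw,\qquad w=Fe^{-\sigma_-}.
\end{equation}
For $F'$ on $\Omega_-$ put $w'=F'e^{-\sigma_+}$. Santal\'o's formula gives
\begin{equation}\label{alb}
\la\A F,F'\ra=\int_{\Omega_+}e^{-I\sigma}F\,(F'\circ\Sc)\,d\mu
+\int_{SM}w'\,Ku .
\end{equation}
If $0\leq F\leq1$, then $w+QK1\leq1$, and iteration gives $0\leq u\leq1$. Thus
$\A$ is a contraction on $L^\infty$. Its adjoint is the albedo operator of the
adjoint equation. Therefore $\A$ is also a contraction on $L^1(d\mu)$ and on
$L^2(d\mu)$.

Insert $Ku=\sum_{j\geq1}K(QK)^{j-1}w$ into (\ref{alb}). This represents the
kernel of $\A$ as a finite positive measure $m=\sum_{j\geq0}m_j$ on
$\Omega_+\times\Omega_-$, where $m_j$ accounts for $j$ collisions. The measure
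$m_0$ is carried by the graph of $\Sc$. The measure $m_1$ is the image of
\begin{equation}\label{m1}
e^{-\sigma_-(x,v)-\sigma_+(x,v')}k(x,v',v)\,dx\,dv\,dv'
\end{equation}
under the map which takes $(x,v,v')$ to the entry vector of $(x,v)$ and the
exit vector of $(x,v')$. The next lemma is a form of the decomposition in
\cite{CS,Mc1}.

\begin{lemma}\label{lem:dec}
If $\A_1=\A_2$, then the two media have the same scattering relation and the
same boundary distances, and $I_{g_1}\sigma_1=I_{g_2}\sigma_2$. If $n\geq3$,
they also have the same measure $m_1$.
\end{lemma}

\noindent{\bf Proof.}
Let $j\geq2$. In each factor $Q$, replace the direction and the length of the
flight by its starting point, using polar coordinates. Then $m_j$ becomes the
image of a measure with a density in the collision points $x_1,\dots,x_j$, the
first direction $v$ and the last direction $v'$. In particular the pair
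$((x_1,v),(x_j,v'))$ has an absolutely continuous distribution on
$SM\times SM$. By Santal\'o's formula, $m_j$ is absolutely continuous.

For fixed $(x,v)$, different directions $v'$ have different exit vectors.
Hence $m_1$ gives measure zero to the graph of any continuous map
$\Omega_+\to\Omega_-$, and so do the $m_j$ with $j\geq2$. Restrict the common
measure $m$ to the graph of $\Sc_1$. We find that $\Sc_1=\Sc_2$ and
$I_{g_1}\sigma_1=I_{g_2}\sigma_2$ almost everywhere, and hence everywhere.

For $y\neq y'$ in $\p M$, the gradient of $d_j(y,\cdot)|_{\p M}$ at $y'$ is
the tangential part of the exit vector of the geodesic from $y$ to $y'$. This
vector is determined by $\Sc$. Since $\p M\setminus\{y\}$ is connected and
$d_j(y,y)=0$, the boundary distances agree.

Finally, $m_1$ is carried by a smooth image of a manifold of dimension $3n-2$.
If $n\geq3$, then $3n-2<4n-4=\dim(\Omega_+\times\Omega_-)$. So $m_1$ is the
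singular part of $m-m_0$.
\proofbox

\subsection{Intersecting geodesics and reconstruction of the metric}
For $z\in\Omega_+$ let $\gamma^j_z$ be the maximal $g_j$-geodesic with entry
vector $z$. The following lemma has the role of the theorem on focusing
directions in \cite{KLU}, but it uses no lengths of broken geodesics.

\begin{lemma}\label{lem:foc}
Let $n\geq3$, and let $g_1,g_2$ be simple metrics which agree at the points of
$\p M$ and have the same scattering relation and boundary distances. Let
$x\in M^{\rm int}$. For $y\in\p M$ let $z(y)$ be the initial vector of the
$g_1$-geodesic from $y$ to $x$. Assume that $\gamma^2_{z(y)}$ and
$\gamma^2_{z(\tilde y)}$ intersect whenever $y$ and $\tilde y$ are close
enough. Then all the geodesics $\gamma^2_{z(y)}$ pass through one point
$\psi(x)$, and
\begin{equation}\label{bdf}
d_2(\psi(x),y)=d_1(x,y),\qquad y\in\p M .
\end{equation}
\end{lemma}

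\noindent{\bf Proof.}
We work with the metric $g_2$, extended to $\tilde M$. Put $r(y)=d_1(x,y)$ and
$\gamma_y(s)=\gamma^2_{z(y)}(s+r(y))$.

\noindent{\it Step 1.}
For $\xi\in T_y\p M$ let $J_\xi(s)$ be the derivative of $\gamma_y(s)$ with
respect to $y$ in the direction $\xi$. This is a Jacobi field along
$\gamma_y$, and
\[
J_\xi(-r(y))=\xi+dr(\xi)\,z(y).
\]
The tangential part of $z(y)$ is $-\nabla r$, so this vector is orthogonal to
$z(y)$. As all the geodesics have unit speed, $J_\xi$ is normal for all $s$.
Since $z(y)$ is transversal to $\p M$, the map $\xi\mapsto J_\xi(-r(y))$ is
injective. Thus, locally, the $\gamma_y$ are the normal geodesics of a
hypersurface. Focal points along a normal geodesic are isolated. Hence the
space
\[
N_s=\{\xi\in T_y\p M:\ J_\xi(s)=0\}
\]
is non-trivial for only finitely many $s$ with $\gamma_y(s)\in M$.

\noindent{\it Step 2.}
Let $y(\tau)$ be a curve in $\p M$ with $y(0)=y$ and $y'(0)=\xi$. By
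assumption, $\gamma_{y(\tau)}(a_\tau)=\gamma_y(b_\tau)\in M$ for some
$a_\tau,b_\tau$. Geodesics of $\tilde M$ are minimizing, so
\[
|a_\tau-b_\tau|=d_2(\gamma_y(a_\tau),\gamma_{y(\tau)}(a_\tau))=O(\tau).
\]
Along a sequence $\tau\to0$ we have $a_\tau\to a$ and
$(b_\tau-a_\tau)/\tau\to b$. Then $J_\xi(a)=b\,\dot\gamma_y(a)$, and since
$J_\xi$ is normal, $J_\xi(a)=0$.

Thus $T_y\p M$ is a finite union of the subspaces $N_s$. It is therefore equal
to one of them, say to $N_{s(y)}$. There are no conjugate points, so $s(y)$ is
unique, and hence continuous in $y$. The map
$\xi\mapsto J_\xi'(s(y))$ is injective, because a non-zero Jacobi field cannot
vanish together with its derivative. By the implicit function theorem, applied
to one component of one $J_\xi$, the function $s(y)$ is smooth.

\noindent{\it Step 3.}
Let $P(y)=\gamma_y(s(y))$. In local coordinates on $\p M$, write $J_i$ for the
field of the $i$-th coordinate vector. Then $\p_iP=(\p_is)\dot\gamma_y$. The
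components of $\nabla_j\p_iP=\nabla_i\p_jP$ normal to $\dot\gamma_y$ give
\[
(\p_is)\,J_j'=(\p_js)\,J_i' .
\]
The vectors $J_1',\dots,J_{n-1}'$ are independent and $n-1\geq2$. So $ds=0$.
As $\p M$ is connected, $s$ is a constant $s_0$ and $P$ is a single point.
Moreover $d_2(P,y)=r(y)+s_0$ for all $y$.

Let $y'$ be the common exit point of $\gamma^1_{z(y)}$ and $\gamma^2_{z(y)}$.
The first geodesic passes through $x$ and the second through $P$. Hence
\[
d_2(y,y')=r(y)+r(y')+2s_0=d_1(y,y')+2s_0 ,
\]
and $s_0=0$.
\proofbox

\noindent{\bf Proof of Theorem \ref{main} for $n\geq3$.}
Let $x\in M^{\rm int}$. We have $k_1(x,v',v)>0$ when $v'$ is close to $v$. By
(\ref{m1}), the entry vector of $(x,v)$ and the exit vector of $(x,v')$ then
form a point of the support of $m_1$. By Lemma \ref{lem:dec} this measure is
the same for the second medium. So its support lies in the closed set of pairs
whose $g_2$-geodesics intersect. As $\Sc_1=\Sc_2$, Lemma \ref{lem:foc} applies
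to $x$.

Put $\psi(y)=y$ on $\p M$, so that (\ref{bdf}) holds for all $x\in M$. Every
geodesic segment extends to the boundary as a minimizing geodesic, and so
\[
d_j(x,\tilde x)=\max_{y\in\p M}|d_j(x,y)-d_j(\tilde x,y)| .
\]
Thus $\psi$ preserves distances. By construction
$\psi(\gamma^1_z(t))=\gamma^2_z(t)$ for all $z\in\Omega_+$. This formula shows
that $\psi$ is onto, that it is smooth up to the boundary, and that $d\psi$ is
the identity at $\p M$. Therefore $g_1=\psi^*g_2$, and pulling the second
medium back by $\psi$ does not change $\A_2$.

We may now assume that $g_1=g_2$. Then $I(\sigma_1-\sigma_2)=0$, so
$\sigma_1=\sigma_2$. Two distinct geodesics meet at most once. Hence the map
which defines $m_1$ is injective outside the null set $v'=\pm v$, and
(\ref{m1}) gives $k_1=k_2$.
\proofbox

\subsection{Solutions supported in a half-plane}
In the rest of this section $n=2$. The constants $c,C>0$ depend only on the
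media and on the choice of $\tilde M$.

For $q\in\p\tilde M$ we use polar coordinates $(r,\theta)$ centered at $q$, in
which $g=dr^2+J^2d\theta^2$. They are smooth near $M$, with bounds independent
of $q$. A geodesic which is tangent to a ray $\theta=\rm const$ is that ray.
Hence $\theta$ is strictly monotone along every geodesic which is not a ray.

\begin{lemma}\label{lem:cvx}
There is $\varphi\in C^\infty(M)$ with $\Hess\varphi\geq cg$.
\end{lemma}

\noindent{\bf Proof.}
Let $\varphi_0=\theta+\delta e^{ar}$, where $a>2\max_M|\p_rJ/J|$ and $\delta>0$
is small. A unit vector in the kernel of $d\varphi_0$ has the form
$v=\pm(\p_r-\delta ae^{ar}\p_\theta)+O(\delta^2)$. We have
$\Hess\theta(\p_r,\p_r)=0$ and $\Hess\theta(\p_r,\p_\theta)=-\p_rJ/J$. Thus
\[
\Hess\varphi_0(v,v)=\delta ae^{ar}(a+2\p_rJ/J)+O(\delta^2)>0 .
\]
Take $\varphi=e^{\lambda\varphi_0}$ with $\lambda$ large.
\proofbox

Next we construct a narrow beam whose scattered part stays on one side of it.
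We use a one-sided Green's operator, an idea which goes back to Faddeev
\cite{F}. The special solutions of Curtis and Morrow for planar networks
\cite{CM} are a discrete analogue. The resulting integral equation is of
Volterra type, and this is why $k$ need not be small.

\begin{lemma}\label{lem:half}
Let $(x_0,v_0)\in SM^{\rm int}$, let $\ell$ be the oriented geodesic of
$\tilde M$ through $(x_0,v_0)$, and let $H$ be one of its two closed sides.
Put $\varrho(x)=\dist(x,\ell)$. For small $\eta>0$ there is a bounded solution
$u=w+\tilde u$ of (\ref{rte}) with the following properties.

{\rm (a)} $w(x,v)=\tilde u(x,v)=0$ if $\dist(x,H)>C\eta$.

{\rm (b)} $w\geq0$, and $w$ is supported in the $C\eta$-neighborhood of the
lift of $\ell$ to $S\tilde M$. Moreover $\int w\,dv\leq C\eta^{-1}$
everywhere, and $\int w\,dv\geq c\eta^{-1}$ where $\varrho\leq c\eta$.

{\rm (c)} $\int|\tilde u(x,v)|\,dv\leq C(\eta+\varrho(x))^{-1/4}$.
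\end{lemma}

\noindent{\bf Proof.}
Let $F=\eta^{-2}$ on the geodesics whose lifts to $S\tilde M$ pass within
distance $\eta$ of $(x_0,v_0)$, and let $F=0$ on the others. Put
$w=Fe^{-\sigma_-}$. Then $(X+\sigma)w=0$, and (b) follows from the Lipschitz
continuity of the geodesic flow.

Take for $q$ an end point of $\ell$, so that $\ell=\{\theta=\theta_0\}$. Put
$s=\pm(\theta-\theta_0)$, with the sign chosen so that $s\geq0$ on $H$. On $M$
the functions $|s|$ and $\varrho$ are comparable.

For a bounded $f$, let $Gf$ be the solution of $(X+\sigma)u=f$ which vanishes,
on each geodesic of $M$, at the end where $s$ is smaller. This defines $Gf$
outside the null set of vectors tangent to the rays. Suppose that
$|f(y,v)|\leq b(s(y))$. Polar coordinates centered at $x$ give
\[
\int_{S_xM}|Gf(x,v)|\,dv\leq C\int_{\{y\in M:\,s(y)\leq s(x)\}}
\frac{b(s(y))}{\dist(x,y)}\,dy .
\]
We have $\dist(x,y)\geq c(|r(x)-r(y)|+|s(x)-s(y)|)$. Integration in $r(y)$
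therefore produces a factor at most
$C(1+|\log|s(x)-s(y)||)\leq C|s(x)-s(y)|^{-1/4}$. As $k$ is bounded, we obtain
\[
\int|f|\,dv\leq b(s)\quad\Longrightarrow\quad
\int|GKf|\,dv\leq C\,(Vb)(s),
\]
where
\[
(Vb)(s)=\int_{-\infty}^s(s-t)^{-1/4}b(t)\,dt .
\]
The operator $V^j$ has the kernel
$\Gamma(3/4)^j(s-t)_+^{3j/4-1}/\Gamma(3j/4)$. Hence, on a bounded interval,
the kernel of $\sum_{j\geq1}C^jV^j$ is at most $C'(s-t)_+^{-1/4}$.

By (b), for $f=w$ we may take $b=C\eta^{-1}$ on $[-C\eta,C\eta]$ and $b=0$
elsewhere. It follows that
\[
\tilde u=\sum_{j\geq1}(GK)^jw
\]
converges uniformly, and that $\int|\tilde u|\,dv\leq C(Vb)(s)$. The function
$Vb$ vanishes for $s<-C\eta$ and is at most $C(\eta+|s|)^{-1/4}$. This gives
(a) and (c). Finally $\tilde u=GK(w+\tilde u)$, so $u$ solves (\ref{rte}).
\proofbox

The substitution $v\to-v$ turns the adjoint equation
$-Xu'+\sigma u'=K^*u'$ into an equation of the form (\ref{rte}). So Lemma
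\ref{lem:half} holds for the adjoint equation too.

\subsection{Reconstruction of the scattering kernel on a surface}
We now finish the proof of Theorem \ref{main}. The use of a convex function to
localize the problem follows \cite{UV}.
\medskip

\noindent{\bf Proof of Theorem \ref{main} for $n=2$.}
By Lemma \ref{lem:dec} and \cite{PU}, $g_1=\psi^*g_2$ for some $\psi$ fixing
the boundary. As $g_1=g_2$ on $\p M$, the differential of $\psi$ is the
identity there. So we may assume that $g_1=g_2$, and then
$\sigma_1=\sigma_2=\sigma$ by the injectivity of $I$. Put $D=k_1-k_2$.

\noindent{\it Step 1.}
Let $u$ be a bounded solution of (\ref{rte}) for $k_1$, and let $u'$ be a
bounded solution of the adjoint equation for $k_2$. Let $u_2$ be the solution
for $k_2$ with the same incoming values as $u$. Since $\A_1=\A_2$, the
difference $u-u_2$ vanishes on $\Omega_+$ and on $\Omega_-$. It satisfies
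$(X+\sigma-K_2)(u-u_2)=(K_1-K_2)u$. Multiplying by $u'$ and integrating by
parts along geodesics, we get
\begin{equation}\label{id}
\int_M\int_{S_xM}\int_{S_xM}u'(x,v')\,D(x,v',v)\,u(x,v)\,dv\,dv'\,dx=0 .
\end{equation}

\noindent{\it Step 2.}
Suppose that $D\neq0$. Let $Z$ be the closure of the set of $x$ with
$D(x,\cdot,\cdot)\neq0$, and let $\varphi_*=\max_Z\varphi$, where $\varphi$ is
given by Lemma \ref{lem:cvx}. For a small $\e>0$ put
\[
O=\{x\in M:\ \varphi(x)>\varphi_*-\e^2\},\qquad
N=\sup_{x\in O,\ v,v'}|D(x,v',v)|>0 .
\]
Choose $x_0\in O\cap M^{\rm int}$ and linearly independent
$v_0,v_0'\in S_{x_0}M$ with $|D(x_0,v_0',v_0)|\geq N/2$. Let $\ell,\ell'$ be
the corresponding geodesics, and let $\beta\in(0,\pi)$ be the angle between
them.

Let $e=\pm v_0$ and $e'=\pm v_0'$, with the signs chosen so that
$d\varphi(e)\geq0$ and $d\varphi(e')\geq0$. In normal coordinates at $x_0$ the
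geodesics $\ell$ and $\ell'$ are straight lines. The sector spanned by $e$ and
$e'$ is the intersection of a side $H$ of $\ell$ and a side $H'$ of $\ell'$.
Along each ray of this sector, $\varphi$ has non-negative initial derivative.
Hence
\[
\varphi(x)\geq\varphi(x_0)+c\,\dist(x,x_0)^2,\qquad x\in H\cap H'\cap M .
\]
It follows that $H\cap H'\cap M\subset O$ and
$H\cap H'\cap Z\subset B(x_0,C\e)$.

Let $u=w+\tilde u$ and $u'=w'+\tilde u'$ be the solutions given by Lemma
\ref{lem:half} for $(\ell,H)$ and $(\ell',H')$. We take $\eta$ small,
depending on all the previous choices. By (a) and compactness, only points of
$O\cap B(x_0,2C\e)$ then contribute to (\ref{id}), and the same holds for each
of the four terms into which (\ref{id}) splits. At these points $|D|\leq N$.

\noindent{\it Step 3.}
We estimate the four terms in normal coordinates at $x_0$. Distances and areas
in these coordinates are uniformly comparable to those of $g$. Let
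$\varrho,\varrho'$ be the distances to $\ell,\ell'$.

As $\eta\to0$, the support of $w(x,v)w'(x,v')$ shrinks to $(x_0,v_0,v_0')$. So
for small $\eta$ the function $D$ has a constant sign on it, and
$|D|\geq N/4$ there. The set $\{\varrho\leq c\eta,\ \varrho'\leq c\eta\}$
contains a parallelogram of area at least $c\eta^2/\sin\beta$. By (b),
\[
\Big|\int w'Dw\Big|\geq\frac{cN}{\sin\beta}.
\]
Let $t$ be the coordinate along $\ell$. On the strip $\varrho\leq C\eta$ we
have $\eta+\varrho'\geq c|t|\sin\beta$. By (b) and (c),
\[
\Big|\int\tilde u'Dw\Big|\leq CN\int_{|t|\leq C\e}(|t|\sin\beta)^{-1/4}\,dt
\leq\frac{CN\e^{3/4}}{(\sin\beta)^{1/4}} .
\]
The term with $w'$ and $\tilde u$ has the same bound. Finally, by (c) and the
Cauchy--Schwarz inequality,
\[
\Big|\int\tilde u'D\tilde u\Big|\leq
CN\int_{B(x_0,2C\e)}(\varrho\varrho')^{-1/4}\,dx\leq CN\e^{3/2}.
\]
Substitute these bounds in (\ref{id}) and multiply by $\sin\beta/N$. We get
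$c\leq C\e^{3/4}$, with constants independent of $\e$, $x_0$ and $\beta$. This
is false for small $\e$. Hence $D=0$.
\proofbox

\section{Proofs for the diffuse measurements.}

\subsection{Notations}
Let
\[
\Ln=\{(y,v):\ v\in S^{n-1},\ y\cdot v=0,\ |y|<1\}
\]
be the set of oriented lines $y+\R v$ which meet $B$. We identify both
$\Omega_+$ and $\Omega_-$ with $\Ln$ by taking the straight line through a
boundary vector. Then $d\mu=dy\,dv$. In this section $I$ is always the
Euclidean X-ray transform, restricted to $\Ln$. For a source $h$ put
\[
P_-h(y,v)=\int_{-\infty}^0h(y+tv,v)\,dt,\qquad
P_+h(y,v)=\int_0^\infty h(y+tv,v)\,dt .
\]
A ray which leaves $B$ does not return. So $u^h$ has the incoming values
$P_-h$. Outside $B$, the difference of the solutions for the two media
vanishes except on the rays leaving $B$, and it is constant on each of these.
Therefore
\begin{equation}\label{data}
(\Lambda^m_1-\Lambda^m_2)(h,h')=\la(\A_1-\A_2)P_-h,\,P_+h'\ra,\qquad
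h,h'\in\Pm_m .
\end{equation}

\subsection{Virtual sources}
We show that isotropic sources in $U$ can imitate the full X-ray transform of
a function concentrated at any point of $B$. This is a property of nonlocal
operators. It is of the same kind as the exterior approximation in the
fractional Calder\'on problem \cite{GSU} and the unique continuation for the
normal operator of $I$ in \cite{IM}.

\begin{lemma}\label{lem:runge}
The closure of $P_\pm\Pm_0$ in $L^2(\Ln)$ contains $I\phi$ for every
$\phi\in C_0^\infty(\R^n)$. If $n=2$, then $P_\pm\Pm_1$ is dense in
$L^2(\Ln)$.
\end{lemma}

\noindent{\bf Proof.}
By the symmetry $v\to-v$ it is enough to consider $P_-$. Let $f\in L^2(\Ln)$
be real and orthogonal to $P_-\Pm_0$. Extend $f$ by zero to $|y|\geq1$, and
put
\[
W(x)=\int_{S^{n-1}}f(x-(x\cdot v)v,v)\,dv .
\]
Then $W$ is locally integrable and $\int W\phi=\la f,I\phi\ra$. We must show
that $W=0$.

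\noindent{\it Step 1.}
Let $\phi(x)=a(|x|)Y(x/|x|)$, where $a\in C_0^\infty((1,\infty))$ and $Y$ is a
polynomial. Using $r=|y+tv|$ as the variable of integration, we get
$P_\pm\phi=\int a(r)\,Y^\pm_{1/r}\,dr$, where
\[
Y^\pm_\tau(y,v)=\frac{Y\big(\tau y\pm\sqrt{1-\tau^2|y|^2}\,v\big)}
{\sqrt{1-\tau^2|y|^2}} .
\]
The map $\tau\mapsto Y^-_\tau$ is holomorphic in the disc $|\tau|<1$, with
values in $L^\infty(\Ln)$. By assumption, $\la f,Y^-_\tau\ra=0$ for
$1/R_2<\tau<1/R_1$. Hence this holds for all $\tau\in(-1,1)$ and all $Y$.

If $\check Y(\omega)=Y(-\omega)$, then $Y^+_\tau=\check Y^-_{-\tau}$. So
$\la f,Y^+_\tau\ra=0$ as well, and $f$ is orthogonal to
$I\phi=P_-\phi+P_+\phi$. Polynomials are dense in $C(S^{n-1})$, and therefore
$W=0$ almost everywhere outside $B$. In particular, the Fourier transform
$\hat W$ is an entire function.

\noindent{\it Step 2.}
For $\xi\perp v$ let
$\hat f(\xi,v)=\int_{v^\perp}e^{-iy\cdot\xi}f(y,v)\,dy$. The Fourier slice
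theorem gives, for almost all $\xi$,
\begin{equation}\label{slice}
|\xi|\,\hat W(\xi)=2\pi\int_{S^{n-1}\cap\xi^\perp}\hat f(\xi,v)\,dv .
\end{equation}
For $n=2$ the integral is a sum of two terms. By Fubini's theorem, for almost
all $\omega\in S^{n-1}$ the function $v\mapsto\|f(\cdot,v)\|_{L^1}$ is
integrable over $S^{n-1}\cap\omega^\perp$. Since $f$ has bounded support,
\[
E_\omega(\lambda)=2\pi\int_{S^{n-1}\cap\omega^\perp}
\hat f(\lambda\omega,v)\,dv
\]
is then an entire function of $\lambda$. By (\ref{slice}), for almost all
$\omega$ it equals $\lambda\hat W(\lambda\omega)$ for $\lambda>0$ and
$-\lambda\hat W(\lambda\omega)$ for $\lambda<0$. Both identities extend to all
$\lambda$. Hence $\hat W(\lambda\omega)=0$, and $W=0$.

\noindent{\it Step 3.}
Let $n=2$, and let $f$ be orthogonal to $P_-\Pm_1$. Then $f$, $v_1f$ and
$v_2f$ are orthogonal to $P_-\Pm_0$. By the previous steps, the right side of
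(\ref{slice}) vanishes for each of them. If $\pm v$ are the unit vectors
orthogonal to $\xi$, this says that
\[
\hat f(\xi,v)+\hat f(\xi,-v)=0,\qquad
v\,\big(\hat f(\xi,v)-\hat f(\xi,-v)\big)=0 .
\]
Thus $f=0$.
\proofbox

\noindent{\bf Proof of Theorem \ref{diffuse} (ii).}
The operators $\A_j$ are bounded on $L^2(\Ln)$. By (\ref{data}) and Lemma
\ref{lem:runge}, $\A_1=\A_2$. Both metrics are Euclidean at $\p B$, so Theorem
\ref{main} applies.
\proofbox

\subsection{Concentrated sources}
From now on the metric is Euclidean. Let
\[
Eb(x)=\int_B|x-z|^{1-n}b(z)\,dz .
\]
This is a compact self-adjoint operator on $L^2(B)$. Below, $\|\cdot\|$ is the
norm of $L^2(B)$, and $w,w'$ are as in (\ref{sol}) and (\ref{alb}).

\begin{lemma}\label{lem:born}
Let $F,F'$ be bounded. Suppose that $\int|F(x,v)|\,dv$ and
$\int|F'(x,v)|\,dv$ are at most $\rho(x)$ for $x\in B$. Then
\[
\la\A F,F'\ra=\int_\Ln e^{-I\sigma}FF'\,d\mu+\int_{SM}w'Kw
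+O(\|E\rho\|\,\|\rho\|),
\]
and the second term on the right is $O(\|\rho\|^2)$.
\end{lemma}

\noindent{\bf Proof.}
We have $|Kw|\leq C\rho$, which gives the last claim. By (\ref{sol}) and
(\ref{alb}), the remainder is $\int w'KQKu$. Let $b=\int|u|\,dv$. Since
$u=w+RKw$ and $R$ is bounded on $L^2$, we have $\|b\|\leq C\|\rho\|$. Also
$|Ku|\leq Cb$, so that $\int|QKu|\,dv\leq CEb$ by polar coordinates. The
remainder is thus at most $C\int\rho\,Eb=C\int b\,E\rho$.
\proofbox

\noindent{\bf Proof of Theorem \ref{diffuse} (i).}
By (\ref{data}) and Lemma \ref{lem:runge},
\begin{equation}\label{virt}
\la(\A_1-\A_2)I\phi,I\phi'\ra=0,\qquad\phi,\phi'\in C_0^\infty(\R^n).
\end{equation}
Fix $x_0\in B$, and put $\phi_\e(x)=\phi((x-x_0)/\e)$ and
\[
\rho_\e(x)=\e^n(\e+|x-x_0|)^{1-n}.
\]
In polar coordinates,
$\int I\phi_\e(x,v)\,dv=2\int\phi_\e(z)|x-z|^{1-n}\,dz$. Hence
\begin{equation}\label{rho}
\int|I\phi_\e(x,v)|\,dv\leq C\rho_\e(x),
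\end{equation}
and if $\phi\geq0$ is not zero, the left side is also at least $c\rho_\e(x)$.
Here the constants depend on $\phi$ and $x_0$, but not on $\e$.

The quantity $\|\rho_\e\|^2$ is comparable to $\e^{n+2}$ for $n\geq3$, and to
$\e^4\log(1/\e)$ for $n=2$. Outside any fixed neighborhood of $x_0$, the
integral of $\rho_\e^2$ is $O(\e^{2n})=o(\|\rho_\e\|^2)$. So the probability
measures $\|\rho_\e\|^{-2}\rho_\e^2\,dx$ converge to $\delta_{x_0}$, and
$\rho_\e/\|\rho_\e\|$ tends weakly to zero in $L^2(B)$. As $E$ is compact,
\begin{equation}\label{small}
\|\rho_\e\|^2=o(\e^{n+1}),\qquad\|E\rho_\e\|=o(\|\rho_\e\|).
\end{equation}

\noindent{\it Step 1.}
Let $\Delta=e^{-I\sigma_1}-e^{-I\sigma_2}$. This is a continuous function on
$\Ln$ which does not depend on the orientation of the line. Write
$\Delta_0(v)$ for its value on the line $x_0+\R v$. By (\ref{virt}), Lemma
\ref{lem:born} and (\ref{small}),
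\[
\int_\Ln\Delta\,I\phi_\e\,I\phi'_\e\,d\mu=o(\e^{n+1}).
\]
Rescale about $x_0$, divide by $\e^{n+1}$, and let $\e\to0$. We obtain
\[
\int_{\R^n}\int_{\R^n}\Delta_0\Big(\frac{x-z}{|x-z|}\Big)
\frac{\phi(x)\phi'(z)}{|x-z|^{n-1}}\,dx\,dz=0
\]
for all $\phi,\phi'$. Thus $\Delta_0=0$. Since $x_0$ was arbitrary,
$I\sigma_1=I\sigma_2$, and $\sigma_1=\sigma_2$.

\noindent{\it Step 2.}
Now let $k_j=\kappa_jp$. Take $F=F'=I\phi_\e$ with $\phi\geq0$ not zero. By
Step 1, the first terms in Lemma \ref{lem:born} are equal for the two media,
and so are the functions $w$ and $w'$. Hence (\ref{virt}) and (\ref{small})
give
\[
\int_B(\kappa_1-\kappa_2)(x)\,\Theta_\e(x)\,dx=o(\|\rho_\e\|^2),
\]
where
\[
\Theta_\e(x)=\int\!\!\int w'(x,v')\,p(x,v',v)\,w(x,v)\,dv\,dv' .
\]
The function $p$ and the attenuation factors lie between two positive
constants. By (\ref{rho}) and the lower bound after it,
$c\rho_\e^2\leq\Theta_\e\leq C\rho_\e^2$. So the measures $\Theta_\e\,dx$ have
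mass comparable to $\|\rho_\e\|^2$, and after normalization they converge to
$\delta_{x_0}$. As $\kappa_1-\kappa_2$ is continuous,
$\kappa_1(x_0)=\kappa_2(x_0)$.
\proofbox

\end{document}
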